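\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd,enumerate}

\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}_m}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\cl}{cl}

\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lema}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[equation]{Definition}
\newtheorem{obs}[equation]{Remark}

\title{Pull-backs and products for higher Chow groups with modulus}
\author{Claude}
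\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the higher Chow groups with modulus of Binda and Saito are contravariant for arbitrary morphisms, and that they carry an associative and graded commutative product. The only hypothesis on the quasi-projective pair $(X,D)$ is that $X\setminus D$ be smooth. In particular, additive higher Chow groups are contravariant on all smooth quasi-projective varieties. Chow's moving lemma is false in this generality. We replace it by a description of the cycle complex in terms of motivic cohomology with supports, which rests on a localization theorem with fixed modulus.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a quasi-projective scheme over a field, and let $D$ be an effective Cartier divisor on $X$ whose complement $U$ is smooth. In \cite{BS}, Binda and Saito attached to this pair the \emph{higher Chow groups with modulus} $CH^r(X|D,n)$. They are the homology groups of a subcomplex of the cubical version of Bloch's complex \cite{Bl1}. Its elements are the cycles on $U\times\A^n$ that can approach $D$ only when the coordinates of $\A^n$ have poles of sufficiently high order. Special cases are the additive higher Chow groups of Bloch--Esnault and Park \cite{BE,Pa}, and the Chow groups of zero-cycles with modulus of Kerz and Saito \cite{KS}.

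Flat pull-backs, proper push-forwards and external products can be defined directly on cycles. Beyond these operations, the following results are known.
\begin{itemize}
\item The additive groups have pull-backs on smooth projective varieties, by Krishna--Levine \cite{KL} and Krishna--Park \cite{KP1}, and on smooth affine varieties, by Kai \cite{Kai}.
\item If $X$ is smooth, then $CH^*(X|D,n)$ is a module over the ordinary Chow ring of $X$, and this yields certain pull-backs \cite{KP2}.
\item Pull-backs and products exist for general pairs once the groups are replaced by the \emph{Nisnevich hypercohomology} of the cycle complex \cite{Kai}.
\end{itemize}
For the groups $CH^r(X|D,n)$ themselves, two basic questions have, to our knowledge, remained open.
\begin{enumerate}[(1)]
\item Are they contravariant for arbitrary morphisms of pairs?
\item Do they form a graded commutative ring?
\end{enumerate}
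The classical way to answer such questions is to move cycles into general position. With a modulus this can be impossible, even on a smooth projective surface (Remark \ref{nomoving}). Deformation to the normal cone would require a localization sequence, and the obvious form of that sequence is false \cite{Kr}.

In this paper we answer both questions affirmatively, with integral coefficients and over any field. We make no assumption on the singularities of $D$, or on those of $X$ along $D$.

\medskip

We now outline the construction. By semipurity, a codimension $r$ cycle is the same thing as a motivic cohomology class of degree $2r$ and weight $r$ with support in codimension $r$. Descriptions of cycle complexes of this kind were used by Bloch \cite{Bl2}, and in cubical form by Burgos Gil and Feliu \cite{BF}, to construct regulators. They also underlie Levine's homotopy coniveau tower \cite{Le4}. We drop all conditions of dimension on the supports and keep only the modulus condition. Thus we put
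$$\cH^r(X|D,n)=\colim_W R\Gamma_W(U\times\A^n,\Z(r)[2r]),$$
where $W$ runs over \emph{all} closed subsets that satisfy the modulus condition. This family of supports is stable under inverse images and products, so the total complex $|\cH^r(X|D,\bullet)|$ has pull-backs and products. The problem is to show that it still computes $CH^r(X|D,*)$.

For this we prove a localization theorem on $U$. Bloch's proof of localization \cite{Bl3}, extended by Levine \cite{Le3}, subdivides the corners of a cube by monomial maps. These maps raise the order of the poles at infinity, and so they do not preserve the modulus. Our remedy is to attach a collar to each face, and to push the cycle forward by the $N$-th power map in the collar variables. This multiplies its class by a power of $N$, and it makes the modulus condition $N$ times stronger in exactly the variables that will be subdivided. The subdivision can be chosen before $N$, so for large $N$ nothing is lost. Two coprime values of $N$ then give an integral statement.

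The results are the following.
\begin{itemize}
\item {\bf Theorem \ref{localization}} (\emph{Localization}): cycles on open subsets of $U$, with the modulus condition imposed on all of $X$, satisfy localization.
\item {\bf Theorem \ref{comparison}} (\emph{Comparison}): the cycle class induces isomorphisms
$$CH^r(X|D,n)\xrightarrow{\cong}H_n(|\cH^r(X|D,\bullet)|).$$
\item {\bf Theorem \ref{pullback}} (\emph{Pull-back}): a morphism $f:X'\to X$ with $D'\subset f^{-1}(D)$ as closed subschemes induces functorial maps
$$f^*:CH^r(X|D,n)\to CH^r(X'|D',n).$$
They agree with the pull-back of cycles whenever the latter is defined.
\item {\bf Theorem \ref{product}} (\emph{Product}): there are associative and graded commutative products
$$CH^r(X|D,n)\otimes CH^s(X|D',m)\to CH^{r+s}(X|D+D',n+m),$$
compatible with pull-backs. In particular $CH^*(X|D,*)$ is a ring, in general without unit.
\end{itemize}

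\medskip

Section 1 fixes the notation and collects facts on cubical objects, on the modulus condition and on general position in toric varieties. Section 2 contains the localization theorem. In Section 3 we compare cycles with cohomology with supports, and in Section 4 we construct the pull-backs and the products.

\section{Preliminaries}

\subsection{Notation on cycles}
All schemes are quasi-projective over a field $k$. Unless otherwise stated, cycles have a fixed codimension $r\ge0$. Let $T$ be a closed subset of a scheme and $S$ a smooth locally closed subscheme. We say that $T$ is \emph{admissible on $S$} if $T\cap S$ has codimension at least $r$ in $S$. A cycle is admissible on $S$ if its support is.

If $g$ is a morphism of smooth schemes and $g^{-1}(\supp Z)$ has codimension at least $r$, then the cycle $g^*Z$ is defined. This operation is additive, is compatible with composition, and satisfies the projection formula \cite[Chapters 6 and 8]{Fu}.

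\subsection{Cubical objects}
A \emph{face} of $\A^n$ is obtained by setting some of the coordinates, possibly none, equal to $0$ or $1$. Let $\square$ be the category with objects $\A^n$, $n\geq0$, whose morphisms are generated under composition and product by the permutations of coordinates, the points $0,1:\A^0\to\A^1$, the projection $\A^1\to\A^0$ and the multiplication $\mu:\A^2\to\A^1$. A morphism of $\square$ maps every face flatly onto a face.

A \emph{cubical object} is a contravariant functor on $\square$. For a cubical abelian group $C$, with face maps $\delta_i^\varepsilon$, we denote by $|C|$ the complex of the groups $C_n$ modulo degenerate elements, with differential $\sum_i(-1)^i(\delta_i^0-\delta_i^1)$. For a cubical or bicubical object $C$ of the derived $\infty$-category $D(\Z)$, we denote by $|C|$ its colimit. Fibres and colimits of complexes are always taken in $D(\Z)$.

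\begin{lema}\label{cubical}
\begin{enumerate}[(i)]
\item For a cubical abelian group, the two meanings of $|C|$ agree.
\item For every cubical object $C$ of $D(\Z)$, the inclusion of the row $m=0$ in the bicubical object $(n,m)\mapsto C_{n+m}$ induces an equivalence $|C|\to|C_{\bullet+\bullet}|$.
\item If $C$ is a cubical abelian group, every class in $H_n(|C|)$ is represented by an element of $C_n$ all of whose faces are zero.
\end{enumerate}
\end{lema}
\begin{proof}
(i) Let $P_n(l)$ be the free abelian group on the morphisms $\A^n\to\A^l$ of $\square$, modulo the degenerate ones. The functor $P_n$ is a direct summand of a representable functor, and $C\otimes_\square P_*$ is the complex $|C|$. So it is enough to see that $P_*$ resolves the constant functor $\Z$. The operator sending $g$ to $(y,s)\mapsto(sg_1(y),g_2(y),\dots,g_l(y))$ is, up to sign, a homotopy between the identity of $P_*(l)$ and a retraction onto $P_*(l-1)$. Finally, $P_*(0)=\Z$.

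(ii) Both sides commute with colimits in $C$, so we may assume that $C$ is a cubical abelian group. The two face maps $|C_{\bullet+1+m}|\to|C_{\bullet+m}|$ in the middle coordinate are homotopic: a homotopy is obtained by counting this coordinate among the first ones. For $m\geq1$, composing with $\mu^*$ shows that the degeneracy $|C_{\bullet+m-1}|\to|C_{\bullet+m}|$ is a homotopy equivalence. Hence $m\mapsto|C_{\bullet+m}|$ is a constant diagram. Since $\square$ has a final object, the claim follows.

(iii) This follows from the homotopy equivalence between the normalized and the refined normalized complex. It is due to Bloch, and it is proved for abstract cubical groups in \cite[\S1.6]{BF}. The maps $h_j$ required there are given by multiplying two consecutive coordinates, with the roles of $0$ and $1$ exchanged.
\end{proof}

\subsection{The modulus condition}
A \emph{pair} $(X,D)$ consists of a scheme $X$ and an effective Cartier divisor $D$ such that $U=X\setminus D$ is smooth.

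Let $R\supset k$ be a valuation ring with fraction field $K$. We write its valuation multiplicatively. For $x\in X(R)$, let $|D(x)|\leq 1$ be the absolute value at $x$ of a local equation of $D$. For $t\in K^n$, put $\|t\|=\prod_i\max(1,|t_i|)$. Then
\begin{equation}\label{norms}
\|t+t'\|\le\|t\|\,\|t'\|,\qquad \|g(t)\|\le\|t\|\quad\text{for $g$ in $\square$}.
\end{equation}

\begin{df}
A subset $W\subset X\times\A^n$ \emph{has modulus} if
$$|D(x)|\cdot\|t\|\ge1$$
for all $R$, all $x\in X(R)$ and all $t\in K^n$ such that the $K$-point $(x,t)$ lies in $W$.
\end{df}

Trivial valuations show that such a subset lies in $U\times\A^n$. The next lemma is a form of the containment lemma of \cite{KP1}. Let $F_\infty=\sum_i\{t_i=\infty\}\subset(\P^1)^n$.

\begin{lema}\label{containment}
Let $\xi$ be a point of $U\times\A^n$, and let $\nu$ be the normalization map of its closure in $X\times(\P^1)^n$. The following are equivalent:
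\begin{enumerate}[(i)]
\item $\{\xi\}$ has modulus;
\item $\nu^*D\le\nu^*F_\infty$;
\item the closure of $\xi$ in $X\times\A^n$ has modulus.
\end{enumerate}
\end{lema}
\begin{proof}
The absolute value at $t$ of a local equation of $F_\infty$ is $\|t\|^{-1}$. Applying (i) to the local rings of the prime divisors of the normalization gives (ii). A point $(x,t)$ as in (iii) defines an $R$-point of the closure of $\xi$ in $X\times(\P^1)^n$. It lifts to the normalization after an extension of $R$, so (ii) implies (iii). Clearly (iii) implies (i).
\end{proof}

In particular, a closed subset of $U\times\A^n$ that has modulus is closed in $X\times\A^n$.

\begin{df}
Let $z^r(X|D,n)$ be the group of cycles on $U\times\A^n$ whose support has modulus and is admissible on $U\times F$ for every face $F$. These groups form a cubical abelian group, and
$$CH^r(X|D,n)=H_n(|z^r(X|D,\bullet)|).$$
\end{df}

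By Lemma \ref{containment}, this is the definition of \cite{BS}, up to the change of coordinates $t\mapsto t/(t-1)$. For $D=\emptyset$ we obtain Bloch's cubical group $z^r(X,\bullet)$.

\subsection{General position in toric varieties}
Let $\T$ be a split torus and $B$ a smooth connected scheme. The first lemma is a case of Kleiman's theorem \cite{Kl}. The second is a version with parameters of the existence of tropical compactifications, and its proof is the one in \cite{Te}.

\begin{lema}\label{kleiman}
Let $P$ be a toric variety with torus $\T$, and let $T\subset B\times P$ be closed and admissible on $B\times O$ for every orbit $O$. Let $\varphi:\Gamma\to P$ be a morphism with $\Gamma$ smooth. For general $c\in\T$, the inverse image of $T$ under $\id\times c\varphi$ has codimension at least $r$ in $B\times\Gamma$.
\end{lema}
\begin{proof}
For every orbit $O$, the map $\T\times B\times\varphi^{-1}(O)\to B\times O$ given by $(c,b,w)\mapsto(b,c\varphi(w))$ is flat. So the inverse image of $T$ has codimension at least $r$, and the same holds in the general fibre over $\T$.
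\end{proof}

\begin{lema}\label{toric}
Let $T\subset B\times\T$ be closed of codimension at least $r$. There is a complete toric variety $P$ with torus $\T$ such that the closure $\widetilde T$ of $T$ in $B\times P$ is admissible on $B\times O$ for every orbit $O$.
\end{lema}
\begin{proof}
Choose a projective closure $\overline B$ of $B$ and a toric embedding $\T\subset\P^l$. Let $\overline T$ be the closure of $T$ in $\overline B\times\P^l$. The map $c\mapsto c^{-1}\overline T$ from $\T$ to the Hilbert scheme is equivariant, so it extends to a projective toric variety $P$. The resulting family over $P$ has fibres of dimension $\dim T$. It contains the inverse image of $\widetilde T$ under the flat map
$$B\times\T\times P\to B\times P,\qquad(b,c,e)\mapsto(b,ce),$$
because it does so over $\T\subset P$. Hence, for $e\in O$, the inverse image of $\widetilde T$ under the flat surjection $B\times\T\times\{e\}\to B\times O$ has codimension at least $r$.
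\end{proof}

\section{Localization with modulus}

In this section we prove the geometric results on which the rest of the paper depends. We fix a pair $(X,D)$ and an integer $n\ge0$, and we put $V=U\times\A^n$. All the groups below decompose along the connected components of $U$, so in the proofs we assume $U$ connected.

\subsection{The localization theorem}
Let $V^\circ\subset V$ be open, with complement $W$. We define three cubical abelian groups.
\begin{itemize}
\item $\cZ_m(V^\circ)$ is the group of cycles on $V^\circ\times\A^m$ whose support has modulus, as a subset of $X\times\A^{n+m}$, and is admissible on $V^\circ\times F$ for every face $F$ of $\A^m$.
\item $\cZ^\partial_m(V^\circ)$ is the subgroup of cycles that are admissible on $(V^\circ\times\A^m)\cap(U\times F)$ for every face $F$ of $\A^{n+m}$.
\item $\cZ_{W,m}$ is the subgroup of $\cZ_m(V)$ of cycles supported on $W\times\A^m$.
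\end{itemize}
Observe that $\cZ^\partial_m(V)=z^r(X|D,n+m)$.

\begin{theo}[Localization]\label{localization}
\begin{enumerate}[(i)]
\item The sequence $|\cZ_W|\to|\cZ(V)|\to|\cZ(V^\circ)|$ is a fibre sequence.
\item The inclusion $|\cZ^\partial(V^\circ)|\to|\cZ(V^\circ)|$ is a quasi-isomorphism.
\end{enumerate}
\end{theo}

The theorem will follow from Propositions \ref{extension} and \ref{translation}. Each of them says that a certain quotient complex is acyclic. To prove this, it is enough to fix an arbitrary prime $\ell$ and show that every homology class is killed by a power of $\ell$. In doing so \emph{we may assume that $k$ is infinite}. Indeed, if $k$ is finite, we pass to the union of its extensions of $\ell$-power degree. A relation obtained there holds over a finite subextension, and we push it forward to $k$.

\subsection{Extension of cycles}
Let $C$ be either $\cZ(V^\circ)$ or $\cZ^\partial(V^\circ)$. Let $C^{\rm ext}_m\subset C_m$ consist of the cycles whose closure in $V\times\A^m$ is admissible on $V\times F$ for every face $F$ of $\A^m$. This is a cubical subgroup.

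\begin{prop}\label{extension}
The complex $|C/C^{\rm ext}|$ is acyclic.
\end{prop}
\begin{proof}
Let $\cS=\{V^\circ\}$ in the first case. In the second case, let $\cS$ consist of the schemes $V^\circ\cap(U\times F_0)$, for $F_0$ a face of $\A^n$. By Lemma \ref{cubical} (iii), a homology class of degree $l$ is represented by a cycle $Z\in C_l$ whose faces $\delta_i^\varepsilon Z$ all lie in $C^{\rm ext}$. Let $\overline Z$ be the closure of $\supp Z$ in $V\times\A^l$. We choose, in this order, a subdivision, an integer $N$ and a point $c\in\G^l(k)$.

\medskip
\emph{The subdivision.}
Let $F$ be a face of $\A^l$, given by $y_i=\varepsilon_i$ for $i\in I=I(F)$. Let $J=J(F)$ be the complement of $I$, so that $F=\A^J$. The set
$$Z_F=\{(b,y_J,u_I)\in V\times\A^J\times\G^I\mid(b,\varepsilon+u_I,y_J)\in\overline Z\}$$
is closed of codimension at least $r$. Lemma \ref{toric} gives a complete toric variety $P_F$, with fan $\Sigma_F$ in $\R^I$, such that the closure $\widetilde Z_F$ is admissible on $V\times\A^J\times O$ for every orbit $O$.

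Choose a rational simplicial subdivision $\Sigma$ of $\R^l_{\ge0}$ that refines the inverse images of all the $\Sigma_F$ under the coordinate projections. Then every cone of $\Sigma$ contained in $\R^{I(F)}$ lies in a cone of $\Sigma_F$. Fix a total order on the rays of $\Sigma$.

Let $\mathcal K$ be the free abelian group on the symbols $(F,v)$, where $F$ is a face of $\A^l$ and $v=(v_1,\dots,v_m)$, $m\ge0$, is a sequence of non-zero vectors of $\N^{I(F)}\subset\N^l$. We regard $(F,v)$ as a cube $F\times\A^m$, with coordinates $w_j$ on the second factor, and we give $\mathcal K$ the cubical differential. The faces in the first factor act on $F$, the face $w_j=1$ deletes $v_j$, and the face $w_j=0$ is zero. Let $\mathcal K'\subset\mathcal K$ be the subcomplex spanned by the symbols in which $v$ is the increasing sequence of primitive generators of a cone of $\Sigma$.

Filter both complexes by $\dim F$. The graded piece of $\mathcal K$ at $F$ is the augmented complex of sequences in the set $\N^{I(F)}\setminus\{0\}$. That of $\mathcal K'$ is the augmented chain complex of a triangulated simplex. Both are acyclic if $I(F)\neq\emptyset$, and both equal $\Z$ if $I(F)=\emptyset$. Hence $\mathcal K'\to\mathcal K$ is a quasi-isomorphism.

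Next, let $\mathcal L$ be the cellular chain complex of the cube $[0,1]^l\times[0,1]^l$, with coordinates $(y,s)$, modulo the cells contained in one of the sets $\{y_i=\varepsilon,\ s_i=0\}$, $\varepsilon=0,1$. It is the $l$-th tensor power of the corresponding complex for $l=1$. In the latter, the edge $s=0$ is a cycle, homologous to a signed sum of the other three edges. Therefore $\beta=[0,1]^l\times\{0\}$ is homologous in $\mathcal L$ to a cycle
$$\kappa=\sum_F\pm\,F\times\{s_i=1\text{ for }i\in J(F)\}.$$
The cells $F\times\{s_i=1\text{ for }i\notin I'\}$ with $I'\subset I(F)$ span a subcomplex of $\mathcal L$. We embed it in $\mathcal K$ by sending such a cell to $(F,(e_i)_{i\in I'})$, where the $e_i$ are the standard basis vectors. So $\kappa$ is also a cycle of $\mathcal K$, and we can write
\begin{equation}\label{kappa}
\kappa=\kappa'+d\lambda,\qquad\kappa'\in\mathcal K',\quad\lambda\in\mathcal K.
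\end{equation}

\medskip
\emph{The collar.}
Let $N$ be a power of $\ell$ that is at least the sum of the entries of each vector occurring in $\kappa'$ or in $\lambda$. Consider the maps
$$\A^l\xleftarrow{\ \sigma\ }\A^l\times\A^l\xrightarrow{\ p\ }\A^l\times\A^l,\qquad
\sigma(y,u)=y+u,\quad p(y,u)=(y,u_1^N,\dots,u_l^N),$$
and denote by $(y,s)$ the coordinates on the target of $p$. Put
$$Y=p_*\sigma^*Z,$$
a cycle on $V^\circ\times\A^l\times\A^l$. Let $F$ be a face and $O$ an orbit of $\G^l$ in $\A^l$. Then $p^{-1}(F\times O)=F\times O$ as sets, and $\sigma$ restricts to a flat map from $F\times O$ to a face of $\A^l$. Since $p$ is finite,
\begin{equation}\label{Yadm}
Y\text{ is admissible on }S\times F\times O\quad\text{for all }S\in\cS.
\end{equation}
The projection formula and the equality $p^*\{s_i=0\}=N\{u_i=0\}$ give
\begin{equation}\label{Yfaces}
Y|_{s=0}=N^lZ,\qquad Y|_{y_i=\varepsilon,\,s_i=0}=N\,Y_i^\varepsilon,
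\end{equation}
where $Y_i^\varepsilon$ is obtained from $\delta_i^\varepsilon Z$ in the same way as $Y$ from $Z$.

For a sequence $v$, let $\varphi_v:\A^m\to\A^l$ be the monomial map $w\mapsto\prod_jw_j^{v_j}$. We consider the following finite collection of couples $(F,\varphi)$, with $F$ a face of $\A^l$ and $\varphi:\A^m\to\A^l$ a morphism: those in which $\varphi$ is the inclusion of a face, the couples $(F,\varphi_v)$ for $(F,v)$ occurring in \eqref{kappa}, and all the faces of these. By the choice of $N$, they all satisfy
\begin{equation}\label{degree}
\|\varphi(w)\|\le\|w\|^N.
\end{equation}
For $c\in\G^l(k)$, let $\langle F,\varphi\rangle$ be the pull-back of $Y$ under
$$V^\circ\times F\times\A^m\to V^\circ\times\A^l\times\A^l,\qquad(b,y,w)\mapsto(b,y,c\varphi(w)).$$

\begin{lema}\label{brackets}
For general $c$, the following hold for all the couples in the collection.
\begin{enumerate}[(i)]
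\item The cycle $\langle F,\varphi\rangle$ is defined and belongs to $C$. Its faces are obtained by taking faces of $(F,\varphi)$.
\item If the coordinate $\varphi_i$ is zero for some $i\in I(F)$, then $\langle F,\varphi\rangle\in C^{\rm ext}$.
\item If $(F,v)$ is a generator of $\mathcal K'$, then $\langle F,\varphi_v\rangle\in C^{\rm ext}$.
\end{enumerate}
\end{lema}
\begin{proof}
(i) By \eqref{Yadm}, Lemma \ref{kleiman} applies with $B=S\times F'$, for each face $F'\subset F$, and with $\Gamma$ any face of $\A^m$. This shows that the cycle is defined and satisfies the admissibility conditions. The assertion on faces follows from the functoriality of pull-backs.

It remains to check the modulus. Let $(x,t,y,w)$ be a $K$-point of the support, with $x\in X(R)$. After extending the valued field $K$, there is $u\in K^l$ such that $u_i^N=c_i\varphi_i(w)$ and $(x,t,y+u)$ lies in $\supp Z$. By \eqref{degree} we have $\|u\|\le\|w\|$. Hence, by \eqref{norms},
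$$1\le|D(x)|\,\|t\|\,\|y+u\|\le|D(x)|\,\|t\|\,\|y\|\,\|w\|.$$
The fixed coordinates of $y\in F$ do not contribute to $\|y\|$, so this is the required inequality.

(ii) By \eqref{Yfaces}, the cycle $\langle F,\varphi\rangle$ is a pull-back of $NY_i^{\varepsilon_i}$. Since $\delta_i^{\varepsilon_i}Z\in C^{\rm ext}$, the proof of \eqref{Yadm} shows that the closure of $Y_i^{\varepsilon_i}$ is admissible on $V\times F'\times O$, for all faces $F'$ and orbits $O$ of $\A^{l-1}$. Now apply Lemma \ref{kleiman} to this closure.

(iii) Consider the toric variety $P=\G^J\times P_F$, with torus $\G^l$. Its $N$-th power map is finite and preserves every orbit. Let $\widetilde Y\subset V\times F\times P$ be the image under this map of
$$\{(b,y_J,u_J,e)\in V\times F\times\G^J\times P_F\mid(b,y_J+u_J,e)\in\widetilde Z_F\}.$$
For every face $F'\subset F$, the addition $F'\times\G^J\to\A^J$ is flat. So $\widetilde Y$ is closed, and it is admissible on $V\times F'\times O$ for every orbit $O$ of $P$. Moreover, it contains $\supp Y\cap(V^\circ\times F\times\G^l)$.

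The vectors $v_j$ lie in a single cone of $\Sigma_F$. Hence the restriction of $\varphi_v$ to $\G^m$ extends to a morphism $\widetilde\varphi_v:\A^m\to P$. By (i), no component of $\langle F,\varphi_v\rangle$ lies in a divisor $w_j=0$. Its closure is therefore contained in the inverse image of $\widetilde Y$ under $\id\times c\widetilde\varphi_v$. By Lemma \ref{kleiman}, this inverse image is admissible on $V\times F'\times\Gamma$ for all faces $F'\subset F$ and $\Gamma\subset\A^m$.
\end{proof}

\emph{Conclusion.}
By parts (i) and (ii) of the lemma, the brackets define a chain map $\mathcal L\to|C/C^{\rm ext}|$. By \eqref{Yfaces}, it sends $\beta$ to $N^lZ$.

The brackets also define a chain map $(F,v)\mapsto\langle F,\varphi_v\rangle$ on the subcomplex of $\mathcal K$ spanned by the symbols in \eqref{kappa} and their faces. Indeed, on the face $w_j=0$, the map $\varphi_v$ has a zero coordinate with index in $I(F)$, because $v_j$ is a non-zero vector of $\N^{I(F)}$.

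The two chain maps agree on $\kappa$, and the second one kills $\kappa'$ by part (iii). Since $\beta$ is homologous to $\kappa$ and $\kappa$ to $\kappa'$, the class of $N^lZ$ is zero.
\end{proof}

\subsection{Translation of cycles}
Let $\cZ'\subset\cZ(V)$ be the cubical subgroup of cycles whose restriction to $V^\circ$ belongs to $\cZ^\partial(V^\circ)$. Translations have been used for cycles with modulus in \cite{Kai,Mi}. Here all the coordinates of $\A^n$ must be translated at once, and the $N$-th power map again compensates for the loss of modulus.

\begin{prop}\label{translation}
The complex $|\cZ(V)/\cZ'|$ is acyclic.
\end{prop}
\begin{proof}
Let $Z\in\cZ_m(V)$ have all its faces in $\cZ'$, and let $N\ge n$ be a power of $\ell$. For $c\in k^n$, let $h(Z)$ be the cycle on $V\times\A^m\times\A^1$ obtained by pulling $Z$ back under
$$(x,t,y,u)\mapsto(x,t+uc,y)$$
and pushing forward under $u\mapsto s=u^N$. We have
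$$\|t+uc\|\le\|t\|\max(1,|u|)^n\le\|t\|\max(1,|s|).$$
So $h(Z)$ has modulus, and it belongs to $\cZ_{m+1}(V)$. Its face $s=0$ is $NZ$, and its faces in the coordinates $y$ are the cycles $h(\delta_i^\varepsilon Z)$.

For every face $F_0$ of $\A^n$, the map $(c,t,u)\mapsto t+uc$ from $\A^n\times F_0\times\G$ to $\A^n$ is flat, and so is its restriction to any fixed value of $u$. Hence, for general $c$, the cycles $h(Z)$ and $h(\delta_i^\varepsilon Z)$ are admissible on all the subschemes $U\times F_0\times F\times\G$ and $U\times F_0\times F\times\{1\}$. It follows that the face $s=1$ of $h(Z)$ lies in $\cZ'$. Since $\delta_i^\varepsilon Z\in\cZ'$, so do the cycles $h(\delta_i^\varepsilon Z)$. Thus $NZ$ is a boundary modulo $\cZ'$, and Lemma \ref{cubical} (iii) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{localization}]
By Lemma \ref{containment}, taking closures preserves the modulus. Therefore restriction to $V^\circ$ gives isomorphisms
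$$\cZ(V)/\cZ_W\cong\cZ(V^\circ)^{\rm ext},\qquad\cZ'/\cZ_W\cong\cZ^\partial(V^\circ)^{\rm ext}.$$
The first one and Proposition \ref{extension} prove (i). Both of them, together with Propositions \ref{extension} and \ref{translation}, prove (ii).
\end{proof}

\begin{cor}
Assume that $U$ has pure dimension $d$, and let $W\subset X$ be closed and disjoint from $D$. There is a long exact sequence
$$\cdots\to CH_{d-r}(W,m)\to CH^r(X|D,m)\to CH^r(X\setminus W|D,m)\to CH_{d-r}(W,m-1)\to\cdots$$
\end{cor}
\begin{proof}
Take $n=0$. We have $|D(x)|=1$ whenever the closed point of $x\in X(R)$ lies in $W$. So $|\cZ_W|$ is Bloch's complex of $W$, and $\cZ(U\setminus W)=z^r(X\setminus W|D,\bullet)$.
\end{proof}

\begin{obs}
If the closure $\overline W$ of $W\subset U$ meets $D$, then $\cZ(U\setminus W)$ can be smaller than the cycle group of the pair $(X\setminus\overline W,D\setminus\overline W)$. For this reason the theorem does not conflict with \cite{Kr}, and we do not claim Zariski descent on $X$.
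\end{obs}

\section{Cycles with modulus and cohomology with supports}

In this section we show that the conditions of codimension and of proper intersection can be removed from the definition of $CH^r(X|D,n)$, provided that cycles are replaced by motivic cohomology classes with supports.

\subsection{Motivic cohomology with supports}\label{supports}
We regard $\Z(r)$ as a complex of Zariski sheaves on the category of smooth schemes \cite{MVW}. For any scheme $Y$, let $\Z[Y]$ be the free abelian sheaf that it defines on this category. For $T\subset Y$ closed, put
$$\Z[Y,T]=\Z[Y]/\Z[Y\setminus T],\qquad E^r_T(Y)=R\mathrm{Hom}(\Z[Y,T],\Z(r)[2r]),$$
and write $E^r(Y)=E^r_Y(Y)$. The complex $E^r_T(Y)$ is contravariant for the morphisms $g:(Y',T')\to(Y,T)$ with $g^{-1}(T)\subset T'$. If $Y$ is smooth, it is the fibre of $E^r(Y)\to E^r(Y\setminus T)$.

A stalk of $\Z[Y,T]$ is the free group on those maps from a local scheme to $Y$ that send the closed point into $T$. So $\Z[Y,T]$ is flat, it does not change when $Y$ is replaced by an open neighbourhood of $T$, and
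\begin{equation}\label{tensor}
\Z[Y,T]\otimes\Z[Y',T']\cong\Z[Y\times Y',T\times T'].
\end{equation}

We use the comparison between motivic cohomology and higher Chow groups in the following form.

\begin{prop}\label{known}
Let $Y$ be smooth and let $T\subset Y$ be closed.
\begin{enumerate}[(i)]
\item The map $E^r_T(Y)\to E^r_{T\times\A^1}(Y\times\A^1)$ is an equivalence.
\item If $T$ has codimension at least $r$, then $E^r_T(Y)$ is concentrated in degree zero, where it is the group of codimension $r$ cycles supported on $T$. This identification respects pull-backs of cycles and external products.
\item The resulting map $|z^r(Y,\bullet)|\to|E^r(Y\times\A^\bullet)|\simeq E^r(Y)$ is an equivalence.
\end{enumerate}
\end{prop}
\begin{proof}
These facts follow from \cite{Vo}, \cite[\S12]{FS} and \cite{Bl3}; see also \cite[Lectures 16--19]{MVW}. We explain why the particular map in (iii) is an equivalence.

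For $Y'$ open in $Y\times\A^m$, let $S(Y')$ be the subcomplex of Bloch's simplicial complex formed by the cycles in good position with respect to the faces of $\A^m$. The complex $\Z(r)[2r]$ is represented by $C_*z_{\rm equi}(\A^r,0)$. The maps
$$C_*z_{\rm equi}(\A^r,0)(Y')\to S(Y'\times\A^r)\leftarrow S(Y')$$
are natural for open immersions and for the morphisms of $\square$. They are Zariski local quasi-isomorphisms, by \cite[Proposition 12.1]{FS} and the moving lemma for smooth affine schemes \cite[Part I, Chapter II, \S3.5]{Le2}. So the map in (iii) factors as
$$|z^r(Y,\bullet)|\to|S(Y\times\A^\bullet)|\to|E^r(Y\times\A^\bullet)|.$$
The first arrow and the inclusion $S(Y)\to|S(Y\times\A^\bullet)|$ are the quasi-isomorphisms that compare the cubical and the simplicial complex \cite[Theorem 4.7]{Le1}. Finally, $S(Y)\to E^r(Y)$ is an equivalence by \cite{Bl3}.
\end{proof}

\subsection{The comparison theorem}
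Let $\Phi_n(X|D)$ be the set of closed subsets of $X\times\A^n$ that have modulus. It is directed by inclusion. By \eqref{norms}, these sets are stable under inverse images by the morphisms of $\square$.

\begin{df}
We denote by $\cH^r(X|D,\bullet)$ the cubical object
$$\cH^r(X|D,n)=\colim_{W\in\Phi_n(X|D)}E^r_W(X\times\A^n)=\colim_{W\in\Phi_n(X|D)}E^r_W(U\times\A^n).$$
\end{df}

By Proposition \ref{known} (ii), the colimit over those $W$ that are admissible on all faces is $z^r(X|D,n)$. This gives a morphism of cubical objects
$$\cl:z^r(X|D,\bullet)\to\cH^r(X|D,\bullet).$$

\begin{theo}[Comparison]\label{comparison}
For every pair $(X,D)$ and every $r\geq 0$, the map
$$\cl:|z^r(X|D,\bullet)|\to|\cH^r(X|D,\bullet)|$$
is an equivalence.
\end{theo}
\begin{proof}
Write $z_n=z^r(X|D,n)$, $\cH_n=\cH^r(X|D,n)$ and $\Phi_n=\Phi_n(X|D)$. We first compare the two sides with supports in a fixed $W\in\Phi_n$, and then we let $W$ and $n$ vary.

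\medskip
\emph{Fixed supports.}
Let $V=U\times\A^n$ and let $V^\circ\subset V$ be open. Let $\cH_m(V^\circ)$ be the colimit of $E^r_T(V^\circ\times\A^m)$ over the closed subsets $T\subset V^\circ\times\A^m$ that have modulus. Let $\cB$, $\cB^\partial$ and $\cB_W$ denote the groups $\cZ$, $\cZ^\partial$ and $\cZ_W$ for the pair $(U,\emptyset)$. Enlarging the families of supports gives a commutative square, natural in $V^\circ$ and $m$:
\begin{equation}\label{square}
\begin{CD}
\cZ^\partial_m(V^\circ)@>>>\cH_m(V^\circ)\\
@VVV @VVV\\
\cB^\partial_m(V^\circ)@>>>E^r(V^\circ\times\A^m).
\end{CD}
\end{equation}
Let $W\in\Phi_n$. At each corner, take the fibre of the restriction from $V$ to $V\setminus W$, and then the colimit over $m$. We claim that all four arrows become equivalences.
\begin{itemize}
\item By Theorem \ref{localization}, the left arrow becomes $|\cZ_W|\to|\cB_W|$. This is the identity, because $W\times\A^m$ has modulus.
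\item The bottom arrow is an equivalence after taking the colimit over $m$, for every $V^\circ$. This follows from Theorem \ref{localization} (ii) and Proposition \ref{known} (iii).
\item By Lemma \ref{containment}, every closed subset of $(V\setminus W)\times\A^m$ with modulus is the restriction of an element of $\Phi_{n+m}$. Since $W\times\A^m\in\Phi_{n+m}$, the fibre of $\cH_m(V)\to\cH_m(V\setminus W)$ is
\begin{equation}\label{fibre}
\colim_{T\in\Phi_{n+m}}E^r_{T\cap(W\times\A^m)}(V\times\A^m)=E^r_{W\times\A^m}(V\times\A^m).
\end{equation}
So the right arrow becomes an equivalence.
\end{itemize}
Hence the top arrow becomes an equivalence as well.

\medskip
\emph{Varying supports.}
The top row of \eqref{square} is also natural for the morphisms of $\square$ acting on $\A^n$. So we obtain bicubical objects
\begin{align*}
A_{n,m}&=\colim_{W\in\Phi_n}\ \mathrm{fib}\big(\cZ^\partial_m(V)\to\cZ^\partial_m(V\setminus W)\big),\\
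A'_{n,m}&=\colim_{W\in\Phi_n}\ \mathrm{fib}\big(\cH_m(V)\to\cH_m(V\setminus W)\big),
\end{align*}
which map to $z_{n+m}$ and to $\cH_{n+m}$ respectively. We have just seen that $\gamma:|A|\to|A'|$ is an equivalence.

The closure of the support of a cycle in $\cZ^\partial_0(V\setminus W)$ belongs to $\Phi_n$. So this cycle vanishes when $W$ is enlarged, and therefore $A_{n,0}\simeq z_n$. By \eqref{fibre} and homotopy invariance, $A'_{n,m}\simeq\cH_n$ is constant in $m$. The inclusions of the rows $m=0$ thus give a commutative diagram
$$\begin{CD}
|z_\bullet|@>a>>|A|@>b>>|z_{\bullet+\bullet}|\\
@V{\cl}VV @V{\gamma}VV @VV{\gamma'}V\\
|\cH_\bullet|@>{a'}>>|A'|@>{b'}>>|\cH_{\bullet+\bullet}|,
\end{CD}$$
in which $a'$ is an equivalence. By Lemma \ref{cubical} (ii), $ba$ and $b'a'$ are equivalences. Then $b'$ is an equivalence, and so is $\gamma'b=b'\gamma$. Hence $b$ has both a left and a right inverse. It follows that $b$, $a$ and finally $\cl$ are equivalences.
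\end{proof}

\section{Pull-backs and products}

We now define the two operations on $|\cH^r(X|D,\bullet)|$, and transport them to the cycle complex by Theorem \ref{comparison}.

\subsection{Functoriality}
A \emph{morphism of pairs} $f:(X',D')\to(X,D)$ is a morphism $f:X'\to X$ such that $D'\subset f^{-1}(D)$ as closed subschemes. The basic example is $D'=f^*D$.

Let $z^r_f(X|D,\bullet)$ be the cubical subgroup of cycles $Z$ such that $(f\times\id)^{-1}(\supp Z)$ is admissible on all faces. The pull-back of cycles is defined on this subgroup. If $f$ is flat, it is the whole group.

\begin{theo}[Pull-back]\label{pullback}
The complexes $|z^r(X|D,\bullet)|$ are the values of a contravariant functor from the category of pairs to $D(\Z)$. In particular, every morphism of pairs induces maps
$$f^*:CH^r(X|D,n)\to CH^r(X'|D',n),$$
with $\id^*=\id$ and $(f\circ g)^*=g^*\circ f^*$. The restriction of $f^*$ to $|z^r_f(X|D,\bullet)|$ is the pull-back of cycles.
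\end{theo}
\begin{proof}
For $x\in X'(R)$ we have $|D'(x)|\ge|D(f(x))|$. So the inverse image of an element of $\Phi_n(X|D)$ belongs to $\Phi_n(X'|D')$. Hence $|\cH^r(X|D,\bullet)|$ is a contravariant functor of the pair, and the first assertion follows from Theorem \ref{comparison}. The last one follows from Proposition \ref{known} (ii), applied to the supports that are admissible on all faces together with their inverse images.
\end{proof}

The last assertion shows that $f^*$ agrees with any pull-back defined by means of a moving lemma, such as those of \cite{KP1,Kai}.

\begin{obs}\label{nomoving}
The inclusion of $|z^r_f(X|D,\bullet)|$ in $|z^r(X|D,\bullet)|$ need not be a quasi-isomorphism. Let $X$ be the blow-up of $\P^2$ at a rational point, with exceptional curve $C$, and let $D$ be a line that misses this point. The only integral curve disjoint from $D$ is $C$, and it has infinite order in $\mathrm{Pic}(X)$. So $CH^1(X|D,0)=\Z[C]$. For the inclusion $f:(C,\emptyset)\to(X,D)$, we have $z^1_f(X|D,0)=0$. On the other hand, $f$ factors through $(X,\emptyset)$, so $f^*[C]$ has degree $-1$.
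\end{obs}

\subsection{Product structure}
The product of two pairs is
$$(X,D)\otimes(X',D')=(X\times X',\,D\times X'+X\times D').$$
If $D$ and $D'$ are divisors on the same scheme $X$, the diagonal is a morphism of pairs $\Delta:(X,D+D')\to(X,D)\otimes(X,D')$.

\begin{theo}[Product]\label{product}
For pairs $(X,D)$ and $(X,D')$, the formula $\alpha\cdot\alpha'=\Delta^*(\alpha\times\alpha')$ defines products
$$CH^r(X|D,n)\otimes CH^s(X|D',m)\to CH^{r+s}(X|D+D',n+m).$$
They are associative, they commute with pull-backs, and $\alpha\cdot\alpha'=(-1)^{nm}\alpha'\cdot\alpha$.

Composing with the map $CH^*(X|2D,*)\to CH^*(X|D,*)$ makes $CH^*(X|D,*)$ a contravariant functor from pairs to graded commutative rings without unit. If $X$ is smooth, this ring is an algebra over $CH^*(X,*)$.
\end{theo}
\begin{proof}
Let $(X'',D'')=(X,D)\otimes(X',D')$ be the product of two arbitrary pairs. If $W\in\Phi_n(X|D)$ and $W'\in\Phi_m(X'|D')$, multiplying the two inequalities shows that $W\times W'\in\Phi_{n+m}(X''|D'')$. So \eqref{tensor} and the product $\Z(r)\otimes^L\Z(s)\to\Z(r+s)$ give maps
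$$\cH^r(X|D,n)\otimes^L\cH^s(X'|D',m)\to\cH^{r+s}(X''|D'',n+m),$$
natural in $n$, $m$ and the two pairs. Taking colimits, and using the product functor $\square\times\square\to\square$, we obtain a natural map
$$|\cH^r(X|D,\bullet)|\otimes^L|\cH^s(X'|D',\bullet)|\to|\cH^{r+s}(X''|D'',\bullet)|.$$
By Proposition \ref{known} (ii), it corresponds under $\cl$ to the external product of cycles. Hence the external product commutes with all the pull-backs of Theorem \ref{pullback}.

The product of the complexes $\Z(r)$ is associative and commutative in the derived category of sheaves \cite[Lectures 3 and 15]{MVW}, and the even shifts introduce no signs. So the external product is associative. The two products obtained by exchanging the factors differ by the permutation $\A^{n+m}\cong\A^{m+n}$. This is a natural isomorphism between two functors $\square\times\square\to\square$, and isomorphic functors induce homotopic maps on colimits. The external product is therefore commutative in the derived category, which gives the sign $(-1)^{nm}$ on homology.

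All the assertions now follow from the functoriality of pull-backs, applied to diagonals and to the morphisms $(X,D)\to(X,2D)\to(X,3D)$ given by the identity of $X$. The algebra structure is the case $D'=\emptyset$.
\end{proof}

Recall that the additive higher Chow groups of $Y$ with modulus $m$, defined with the sum condition, are
$$TCH^r(Y,n;m)=CH^r\big(Y\times\A^1\,\big|\,(m+1)(Y\times\{0\}),\,n-1\big).$$

\begin{cor}
The groups $TCH^r(Y,n;m)$ are contravariant for all morphisms of smooth quasi-projective schemes over $k$. They form a module over $CH^*(Y,*)$, compatibly with pull-backs.
\end{cor}
\begin{proof}
Apply Theorems \ref{pullback} and \ref{product} to the morphisms $f\times\id_{\A^1}$ and to the projection $(Y\times\A^1,\emptyset)\to(Y,\emptyset)$.
\end{proof}

\end{document}
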